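\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\DeclareMathOperator{\tr}{tr}

\title{Partial regularity in time for mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For mean curvature flow of hypersurfaces in $\R^{n+1}$, $n\ge2$, we show that the times at which a cylindrical singularity occurs form a set of Hausdorff dimension zero. Consequently a mean convex flow is smooth at almost every time in \emph{every} dimension, and its arrival time satisfies the conclusion of Sard's theorem.
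\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Mean curvature flow through singularities}
Let $M_0\subset\R^{n+1}$, $n\ge2$, be a smooth closed embedded hypersurface. Its evolution by mean curvature becomes singular in finite time and has to be continued as a weak solution. Throughout, $\M$ is an integral Brakke flow starting from $M_0$, and $M_t$ is the time-$t$ slice of its spacetime support.

A point of the support is \emph{regular} if, in a spacetime neighbourhood of it, $\M$ is a smooth embedded flow with multiplicity one. Otherwise it is \emph{singular}. We assume that $\M$ is \emph{unit-regular}: every point of Gaussian density one is regular. Such flows always exist \cite{I,W3,ScW}. A \emph{singular time} is the time coordinate of a singular point.

\subsection{Motivations and connections to other problems}
If $M_0$ is mean convex, the flow moves inwards and $M_t=\{u=t\}$, where the \emph{arrival time} $u$ solves
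\[
|\nabla u|\operatorname{div}\Big(\frac{\nabla u}{|\nabla u|}\Big)=-1
\]
in the viscosity sense. The function $u$ is twice differentiable, and its critical points are the singular points of the flow \cite{CM3}. So the singular times are the critical values of $u$.

Sard's theorem requires $n+1$ derivatives, while $u$ is in general not even $C^2$ \cite{CM4}. With so little regularity a function can be nonconstant on a connected set of critical points \cite{Wh}. Whether this can happen for $u$ must therefore be decided by the equation.

\subsection{Huisken's monotonicity formula and its first consequences}
By the monotonicity formula \cite{Hu}, the parabolic rescalings of $\M$ at a point subconverge to self-similarly shrinking \emph{tangent flows}. A singular point is \emph{cylindrical} if one of its tangent flows is, with multiplicity one,
\[
\{(x,y)\in\R^{m+1}\times\R^k:\ |x|^2=-2ms\},\qquad s<0,
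\]
in suitable orthonormal coordinates. Here $m\ge1$, $k\ge0$ and $m+k=n$. In that case the tangent flow is unique \cite{CIM,CM1}, and the convergence is smooth on compact subsets of $\{s<0\}$.

When $M_0$ is mean convex, its level set flow is a unit-regular integral Brakke flow and all its singular points are cylindrical \cite{W1,W2,W4,HK}.

\subsection{The question of singular times}
Cylindrical singularities can fill a set of dimension $n-1$. What is not clear is how such a set can be spread out in time.
\begin{quote}
\emph{Is a mean convex flow, or more generally a flow with only cylindrical singularities, smooth at almost every time?}
\end{quote}
Colding and Minicozzi \cite{CM2} proved that it is in $\R^3$ and $\R^4$. We answer the question in all dimensions.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $\M$ be as above. The set of times at which $\M$ has a cylindrical singular point has packing dimension zero, and hence Hausdorff dimension zero.
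\end{theorem}

Nothing is assumed about the other singular points of $\M$. When there are none, we obtain the following.

\begin{corollary}\label{cor:main}
Suppose that all singular points of $\M$ are cylindrical, as is the case for mean convex flows. Then:
\begin{itemize}
\item the flow is smooth outside a compact set of times of Hausdorff dimension zero;
\item each connected component of the singular set lies in one time slice.
\end{itemize}
In particular, the critical values of the arrival time of a mean convex flow form a set of Hausdorff dimension zero.
\end{corollary}

The corollary also applies to the flow of a generic closed surface in $\R^3$, by \cite{CCS,BK}. To our knowledge, the bound zero on the dimension is new even for mean convex surfaces.

\subsection{A survey of previous results}
\begin{itemize}
\item White \cite{W1} proved that the singular set of a mean convex flow has parabolic Hausdorff dimension at most $n-1$. For $n=2$ this bounds the dimension of the singular times by $1/2$.

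\item Colding and Minicozzi \cite{CM2} covered the cylindrical singular set by Lipschitz submanifolds, up to a lower dimensional part. They showed that time varies along it by $o(\text{distance}^2)$. This gives smoothness at almost every time, and the second item of Corollary \ref{cor:main}, when all singularities have $k\le2$. That covers $\R^3$, $\R^4$ and $3$-convex flows.

\item Sun and Xue \cite{SX} found a normal form for the flow near a cylindrical point, in a region larger than the parabolic one by the square root of a logarithm. Sun, Wang and Xue \cite{SWX} compared the flow as seen from two singular points. They placed each cylindrical stratum in $C^{2,\alpha}$ submanifolds, up to a lower dimensional part.

\item The same question arises for free boundaries. It is treated for the Stefan problem in three and four space dimensions in \cite{FRS,Co}. See \cite{Ki} for recent progress on its elliptic counterpart.
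\end{itemize}
An estimate that bounds the variation of time by a fixed power of the distance can only answer the question up to a fixed dimension. The argument below works to every order.

\subsection{Future directions and open questions}
We leave the following questions open.
\begin{enumerate}
\item[1.] Does a mean convex flow in $\R^{n+1}$ have only finitely many singular times? Our proof uses smoothness of the equation but not its analyticity, and it does not give this.
\item[2.] Does Theorem \ref{thm:main} hold for tangent flows $\Sigma\times\R^k$, where $\Sigma$ is any closed shrinker? Section \ref{sec:profile} uses that $\Sigma$ is round.
\end{enumerate}

\section{Explanation of the proofs and organization of the paper}

\subsection{}
The proof has two steps.

\smallskip
\noindent\textbf{Step 1.} Fix a cylindrical point and any number $A$. For small $\rho$, at time $\rho^2$ before the singularity, the flow is a smooth tube out to distance $A\rho\sqrt{\log(1/\rho)}$. Its shape is described by one slowly varying matrix.

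\smallskip
\noindent\textbf{Step 2.} For every $\eps>0$, the cylindrical points can be followed down to scale $\rho$ by $\rho^{-\eps}$ smooth charts. Along each chart, the flow seen at scale $\rho$ hardly changes. This forces time to vary by $O(\rho)$ along the chart.

\subsection{Proof of the first step}
We measure the distance from the rescaled flow to the best cylinder in a weighted supremum norm. The leading term of this distance is a quadratic polynomial along the axis, whose matrix approximately solves $\dot Q=-cQ^2$. Hence $Q$ is of order $1/\log(1/\rho)$ at most, and it is asymptotically nonnegative. A barrier carries this information outwards. Since $Q\ge0$, the tube does not become thinner.

This step is a weak form of the normal form in \cite{SX}, which has antecedents for the semilinear heat equation \cite{FK,V}. We claim no novelty for it. We give a proof because we need every value of $A$, and some uniformity in the choice of coordinates.

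\subsection{Proof of the second step}
The scheme resembles one in the work of Franceschini and Serra on the thin obstacle problem \cite{FS}, itself inspired by \cite{FRS}. There, a weak estimate holds at every scale, and nearby singular points impose vanishing conditions on the linearized solution. So at each scale either the estimate improves, or the singular points are confined near a linear space of lower dimension. The result follows by counting scales.

Our argument differs in two ways. First, the linearized solution is replaced by a Taylor polynomial, of high degree $K$, of the map
\[
\text{centre}\ \longmapsto\ \text{the flow seen from that centre at the next scale}.
\]
The polynomial must be small at the singular points. Either it is small everywhere and the weak estimate improves, or the singular points are confined to one of its sublevel sets.

Second, we cannot discard the confined points, because a set of lower dimension may still project onto an interval of times. We parametrize the sublevel set and use it as the domain at the next scale. This device, and the way it divides the loss in the weak estimate by $K$, are due to Yomdin \cite{Y} and Gromov \cite{G}, who used them to study the entropy of smooth maps.

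Yomdin's method needs smooth dynamics, whereas our flow may be singular away from the tube. That part of the flow influences the tube only through a Gaussian tail of size $\rho^{cA^2}$. As $A$ is arbitrary, the tail is negligible to every order.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains local regularity and barrier lemmas. Step 1 is proved in Section \ref{sec:profile}. Section \ref{sec:dichotomy} treats one scale of Step 2, and Section \ref{sec:proof} carries out the iteration.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Fix $m,k\ge1$ with $m+k=n$. A \emph{frame} is an orthogonal map $O$. It gives coordinates $OX=(x,y)\in\R^{m+1}\times\R^k$, and its \emph{axis} is $\{x=0\}$. For $\xi=(a,b)\in\R^{n+1}\times\R$ and $\rho>0$, let $\M^{\xi,\rho}$ be the flow with slices $\rho^{-1}(M_{b+\rho^2s}-a)$. We put $\rho_j=e^{-j/2}$ and
\[
Z(R,I)=\mathbb S^m\times\{|y|<R\}\times I .
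\]

We say that $\M^{\xi,\rho}$ is \emph{graphical} on $Z(R,I)$ if, within $\{|x|<R,|y|<R\}\times I$, it is the smooth multiplicity one flow $\{x=r(\vartheta,y,s)\vartheta\}$, with $r>0$ and $|\nabla r|\le1$. Here $\nabla$ acts in $(\vartheta,y)$. The function $r$ then solves
\begin{equation}\label{eq:graph}
\de_sr=\hat\Delta r-\frac{\hat\nabla^2r(\hat\nabla r,\hat\nabla r)}{W^2}-\frac mr-\frac{|\nabla_\vartheta r|^2}{r^3W^2},\qquad W^2=1+|\hat\nabla r|^2,
\end{equation}
where a hat means that each derivative on the sphere is divided by $r$. For a symmetric $k\times k$ matrix $S\ge0$, our model tube is
\[
r_S(y,s)=\sqrt{2m\,(y\cdot Sy-s)},\qquad s<0 .
\]
It is invariant under parabolic rescaling.

When a cylindrical point $P=(a,b)$ and a frame $O$ are fixed, we write $\hat M_\tau=e^{\tau/2}(M_{b-e^{-\tau}}-a)$ and
\[
V=\frac{|x|^2}{2m}-1,\qquad \omega=(1+|X|^2)^8,\qquad D_O(\tau)=\max_{\hat M_\tau}\frac{|V|}{\omega}.
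\]
Constants may always depend on $n$ and $M_0$.

\subsection{Known results}
We use three standard facts.

\smallskip
\noindent(A) \emph{Compactness} \cite{I,W3,ScW}. The flows $\M^{\xi,\rho}$ have uniformly bounded area ratios. Any sequence of them subconverges, together with the supports, to a unit-regular integral Brakke flow. The convergence is smooth near regular points of the limit.

\smallskip
\noindent(B) \emph{Maximum principle} \cite{AS,HW}. Let $F$ be smooth, and suppose that its restriction to the support of $\M$ in $\{t\le t_0\}$ has a local maximum at $(X_0,t_0)$, with $t_0>0$. Then, at that point, $\de_tF\ge\tr_{\nu^\perp}\nabla^2F$ for some unit vector $\nu$ with $\nabla F\in\R\nu$.

\smallskip
\noindent(C) \emph{The Yomdin--Gromov lemma} \cite{G,PW,Bu}. Let $Y\subset[-1,1]^N$ have dimension at most $d$, and be defined by at most $D$ polynomial equations and inequalities of degree at most $D$. Then $Y$ is the union of the images of at most $C(K,N,D)$ maps $(0,1)^d\to\R^N$ of class $C^K$ whose derivatives of orders $1,\dots,K$ are bounded by $1$.

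\subsection{Propagation of tubes}

\begin{lemma}\label{lem:propagate}
Given $\Lambda\ge15$, $l\ge1$ and $\eta>0$, there is $\delta_0>0$ with the following property. Let $R\ge1/\delta_0$ and $0\le S\le\Lambda R^{-2}$. Suppose that $\M^{\xi,\rho}$ is graphical on $Z(R,(-2,-1))$, with $|r-r_S|\le\delta_0$. Then it is graphical on $Z(\frac9{10}R,(-\frac74,-\frac1\Lambda))$, and $\|r-r_S\|_{C^l}\le\eta$ there.
\end{lemma}

\begin{proof}
Otherwise take a sequence with $\delta_0\to0$, and points $(x_i,y_i)$ in the smaller box near which the conclusion fails.

Suppose first that $x_i$ is bounded, and translate by $(0,y_i)$. Along a subsequence, $r_{S_i}$ converges locally smoothly to $\sqrt{2m(c-s)}$, where $c=\lim y_i\cdot S_iy_i\ge0$. Since $|\nabla r|\le1$, equation \eqref{eq:graph} is uniformly parabolic. By interior estimates, the limit flow given by (A) is this shrinking cylinder, with multiplicity one, for $-2<s<-1$.

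By the avoidance principle its support stays in the shrinking cylinder afterwards. By the constancy theorem and Brakke's inequality, its multiplicity is constant in space and nonincreasing in time. Unit-regularity prevents the multiplicity from dropping to zero before time $c$. So the convergence is smooth for $-2<s<0$, a contradiction.

If $|x_i|\to\infty$, translate by $(x_i,y_i)$. The limit is empty for $-2<s<-1$, hence also later. This is again a contradiction.
\end{proof}

At a cylindrical point, it is enough to know where the support lies.

\begin{lemma}\label{lem:support}
Given a cylindrical point $P$ and $\Lambda,l,\eta$ as above, there are $\delta_1>0$ and $j_1$ with the following property. Let $j\ge j_1$, $1/\delta_1\le R\le j$ and $0\le S\le\Lambda R^{-2}$. Suppose that, in some frame,
\[
|V-y\cdot Sy|\le\delta_1\quad\text{on }\hat M_\tau\cap B_{2R},\qquad j-6\log R\le\tau\le j .
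\]
Then $\M^{P,\rho_j}$ is graphical on $Z(R,(-3,-\frac12))$, and $\|r-r_S\|_{C^l}\le\eta$ there.
\end{lemma}

\begin{proof}
Take $\delta_0$ from Lemma \ref{lem:propagate}, applied with a smaller $\eta$, and let $\delta_1\ll\delta_0$. Put
\[
i_0=j-\lfloor5\log R\rfloor,\qquad R_i=\min\{R,(1.4)^{i-i_0}/\delta_0\}.
\]
We claim that $\M^{P,\rho_i}$ satisfies the hypothesis of Lemma \ref{lem:propagate} with radius $R_i$, for $i_0\le i\le j-2$. Wherever this flow is graphical, our assumption gives $|r-r_S|\le C\delta_1\le\delta_0$. So only graphicality needs proof.

For $i=i_0$ it follows from the smooth convergence to the tangent flow on a fixed box. Indeed, the assumption forces the axis of the frame to be close to that of the tangent flow. The step from $i$ to $i+1$ is Lemma \ref{lem:propagate}, because $\frac9{10}e^{1/2}>1.4$.

Finally $R_{j-2}=R$, and one more application of Lemma \ref{lem:propagate} gives the conclusion.
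\end{proof}

\subsection{Barriers}
For a unit vector $\nu$, let
\[
\square=\de_\tau+\tfrac12X\cdot\nabla-\tr_{\nu^\perp}\nabla^2 .
\]
This is the operator in (B), written for the rescaled flow $\hat M_\tau$.

\begin{lemma}\label{lem:contact}
Let $S\ge0$ and let $\phi(X,\tau)>0$ be smooth. Suppose that $|V-y\cdot Sy|\le\phi$ on $\hat M_\tau$ near $(X_0,\tau_0)$ for $\tau\le\tau_0$, with equality at $(X_0,\tau_0)$. Then, at that point and for some $\nu$,
\[
(\square-1)\phi\le2\tr S+q .
\]
Here $q\le1$ always, and $q\le4(2|S||X|+|\nabla\phi|)^2$ if $\phi\le\frac12$.
\end{lemma}

\begin{proof}
Let $\nu_y$ be the $y$-component of $\nu$. A direct computation gives
\[
(\square-1)V=-|\nu_y|^2/m,\qquad (\square-1)(y\cdot Sy)=-2\tr_{\nu^\perp}S\in[-2\tr S,0].
\]
If $V-y\cdot Sy=\phi$, then (B) gives the claim with $q=0$. If $V-y\cdot Sy=-\phi$, it gives the claim with $q=|\nu_y|^2/m$.

In the second case, suppose that $\phi\le\frac12$. Then $|x|^2\ge m$, so $|\nabla V|\ge m^{-1/2}$. The gradient of $V$ has no $y$-component, and $\nabla V+\nabla(\phi-y\cdot Sy)\in\R\nu$. It follows that $|\nu_y|\le2\sqrt m\,|\nabla(\phi-y\cdot Sy)|$.
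\end{proof}

The weight $\omega$ satisfies
\begin{equation}\label{eq:weight}
(\square-1)\omega\ge\Big(7-\frac C{1+|X|^2}\Big)\omega,\qquad|\nabla\omega|^2\le\frac{C\omega^2}{1+|X|^2}.
\end{equation}

\begin{lemma}\label{lem:growth}
There are $C$ and $L_0\ge8n$ such that, in every frame and for all $s\ge0$,
\begin{align}
D_O(\tau+s)&\le e^{Cs}D_O(\tau),\label{eq:growth}\\
D_O(\tau+s)&\le e^{-s}D_O(\tau)+\sup_{\tau\le\tau'\le\tau+s}\ \sup_{\hat M_{\tau'}\cap B_{L_0}}|V|.\label{eq:exterior}
\end{align}
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:contact} with $S=0$ and $\phi=\kappa(\tau)\omega$. By \eqref{eq:weight}, $q\le(2+C/(1+|X|^2))\phi$. So at a first contact point
\[
\dot\kappa/\kappa\le-5+C/(1+|X|^2).
\]
There is no contact at all if $\dot\kappa/\kappa\ge C$, and none outside a large ball $B_{L_0}$ if $\dot\kappa\ge-\kappa$. The slices are compact, so it suffices to take for $\kappa$ a slight enlargement of either right-hand side.
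\end{proof}

\section{The flow is a tube far beyond the parabolic scale}\label{sec:profile}

\subsection{}
The goal of this section is the following statement.

\begin{proposition}\label{prop:profile}
Let $P$ be a cylindrical point with $k\ge1$. There are a frame $O$, a number $N$ and matrices $S_j\ge0$, $j\ge1$, such that
\begin{equation}\label{eq:slow}
j|S_j|+j^2|S_{j+1}-S_j|\le N
\end{equation}
and the following holds. For all $A\ge1$, $l\ge1$ and $\delta>0$ there is $j_*$ such that, if $j\ge j_*$ and $|O'-O|\le1/j$, then in the frame $O'$ the flow $\M^{P,\rho_j}$ is graphical on $Z(A\sqrt j,(-3,-\frac12))$, with $\|r-r_{S_j}\|_{C^l}\le\delta$.
\end{proposition}

\subsection{The expansion on bounded sets}

\begin{lemma}\label{lem:inner}
There are a frame $O$, matrices $S_j\ge0$ satisfying \eqref{eq:slow} for some $N$, and a constant $C_*$, with the following property. For every $L\ge1$ and all $j$ large in terms of $L$, in any frame $O'$ with $|O'-O|\le2/j$,
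\[
|V-y\cdot S_jy|\le C_*L/j\quad\text{on }\hat M_\tau\cap B_L,\qquad j\le\tau\le j+1 .
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $P$, and all indices are large.

\smallskip
\textbf{Step 1. A slowly varying majorant.} Let $D_j=\min_OD_O(j)$. The convergence to the tangent flow, together with $|V|\le1+|X|^2$, shows that $D_j\to0$. Define
\[
\eps_j=\max\Big\{j^{-2},\ \max_iD_i\min(1,i/j)^2\Big\}.
\]
Then $D_j\le\eps_j\to0$, the sequence $\eps_j$ is nonincreasing, and $j^2\eps_j$ is nondecreasing. Call $O$ a \emph{$j$-frame} if $D_O(j)\le C\eps_j$.

Let $\Pi,\Pi'$ be the projections onto the axes of two frames, and $V,V'$ the corresponding functions. Then $|V-V'|\le|\Pi-\Pi'||X|^2$. A homogeneous quadratic polynomial cannot vanish on an open piece of a cylinder unless it is zero, so also
\[
|\Pi-\Pi'|\le C\sup_{\hat M_j\cap B_{L_0}}|V-V'| .
\]
By \eqref{eq:growth}, the axes of a $j$-frame and of a $(j+1)$-frame therefore differ by $O(\eps_j)$. Summing, every $j$-frame satisfies
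\begin{equation}\label{eq:window}
D_O(j+s)\le C(1+|s|)\eps_j\qquad\text{for }|s|\le j/2 .
\end{equation}

\smallskip
\textbf{Step 2. Linearization.} Let $R_j=\eps_j^{-1/32}$ and $\varrho=\sqrt{2m}$. By \eqref{eq:window}, Lemma \ref{lem:support} applies with $S=0$ and $R=4R_j$, at each integer at bounded distance from $j$. The difference between $r$ and the shrinking cylinder $r_0$ solves a linear uniformly parabolic equation, to which we apply interior estimates.

We find that, for bounded $s$, the set $\hat M_{j+s}\cap\{|x|,|y|\le R_j\}$ is a graph $|x|=\varrho+v(\vartheta,y,j+s)$ with
\begin{equation}\label{eq:vbound}
|\nabla^pv|\le C(1+|s|)\eps_j\,\omega(0,y),\qquad 0\le p\le3 .
\end{equation}
Expanding the rescaled form of \eqref{eq:graph} gives
\begin{equation}\label{eq:v}
\de_\tau v=\mathcal Lv-\frac{v^2}{2\varrho}-\frac{2v\Delta_\vartheta v+|\nabla_\vartheta v|^2}{\varrho^3}+O(\eps_j^3\omega^3),
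\end{equation}
where $\mathcal L=\Delta_y-\frac y2\cdot\nabla_y+\frac1{2m}\Delta_\vartheta+1$.

The operator $\mathcal L$ is self-adjoint with discrete spectrum in $L^2(e^{-|y|^2/4})$. Its kernel consists of the functions
\[
h_Q+By\cdot\vartheta,\qquad h_Q=y\cdot Qy-2\tr Q,
\]
with $Q$ symmetric and $B$ an $(m+1)\times k$ matrix. By \eqref{eq:vbound}, any subsequential limit of $v(\cdot,j+s)/\eps_j$ solves $\de_sw=\mathcal Lw$ for all $s\in\R$, and grows at most linearly in $|s|$. So it is a time-independent element of $\ker\mathcal L$.

We define $(Q,B)$ at a given time by cutting $v$ off between $|y|=R_j/2$ and $|y|=R_j$, and projecting onto $\ker\mathcal L$. Because of the Gaussian weight, all errors caused by the cutoff are $O(\eps_j^3)$.

\smallskip
\textbf{Step 3. Choice of frames.} Compose a $j$-frame with the rotation
\[
\exp\begin{pmatrix}0&\Gamma\\-\Gamma^T&0\end{pmatrix},\qquad|\Gamma|\le C\eps_j .
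\]
This changes $v$ by $\Gamma y\cdot\vartheta+O(|\Gamma|\eps_j\omega^2)$. Hence
\begin{equation}\label{eq:rotate}
(Q,B)\longmapsto(Q,B+\Gamma)+O(|\Gamma|\eps_j+\eps_j^3).
\end{equation}
Starting from a minimizing frame and taking $\Gamma=-B$, we get a $j$-frame $O_j$ in which $B=O(\eps_j^2)$ at time $j$. Let $Q_j=O(\eps_j)$ be the corresponding value of $Q$. By Step 2, in the frame $O_j$,
\begin{equation}\label{eq:neutral}
v(\cdot,j+s)=h_{Q_j}+o(\eps_j)\quad\text{in }C^2_{\rm loc},\ \text{locally uniformly in }s .
\end{equation}

Rotations of the $x$ and $y$ factors preserve the size of $B$. We may therefore arrange that $O_{j+1}$ is obtained from $O_j$ by some $\Gamma_j=O(\eps_j)$.

Now project \eqref{eq:v} onto $\ker\mathcal L$ and integrate over $[j,j+1]$. The projection of $h_Q^2$ is $8h_{Q^2}$. By \eqref{eq:neutral} and dominated convergence, $Q$ changes by $-\frac4\varrho Q_j^2+o(\eps_j^2)$, while $B$ changes by $O(\eps_j^2)$. Then \eqref{eq:rotate} forces $\Gamma_j=O(\eps_j^2)$, and we obtain
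\begin{equation}\label{eq:ode}
Q_{j+1}=Q_j-\tfrac4\varrho Q_j^2+o(\eps_j^2),\qquad|O_{j+1}-O_j|\le C\eps_j^2 .
\end{equation}

\smallskip
\textbf{Step 4. We have $\eps_j\le C/j$.} Apply \eqref{eq:exterior} on $[j-s,j]$, with $s$ large and fixed, and use \eqref{eq:window} and \eqref{eq:neutral}. This gives
\[
D_j\le C|Q_j|+\tfrac12\eps_j .
\]

Suppose that $j\eps_j$ is unbounded. If the maximum defining $\eps_j$ is attained at the index $i$, the two monotonicity properties of $\eps_j$ give $\eps_i=D_i$ and $i\eps_i\ge j\eps_j$. So there is a sequence of indices $i$ with
\[
i\eps_i\to\infty,\qquad|Q_i|\ge c\,\eps_i .
\]
For bounded $s$ we have $s/\eps_i=o(i)$, and hence $\eps_{i+\lfloor s/\eps_i\rfloor}/\eps_i\to1$. By \eqref{eq:ode}, the functions $s\mapsto Q_{i+\lfloor s/\eps_i\rfloor}/\eps_i$ subconverge to a nonzero solution of $\dot Q=-\frac4\varrho Q^2$ defined on all of $\R$. This is impossible, since every nonzero eigenvalue blows up in finite time, either forwards or backwards.

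\smallskip
\textbf{Step 5. The sign.} The least eigenvalue $\mu_j$ of $Q_j$ now satisfies
\[
\mu_{j+1}\le\mu_j-\tfrac4\varrho\mu_j^2+o(j^{-2}).
\]
Fix $\gamma>0$. If $\mu_j\le-\gamma/j$ for one large $j$, then by induction $\mu_i\le\mu_j$ for all $i\ge j$. This contradicts $Q_i\to0$. So $Q_j$ differs from its positive part $Q_j^+$ by $o(1/j)$.

Put $S_j=\frac2\varrho Q_j^+$, and $S_j=0$ for small $j$. Taking the positive part is a Lipschitz map, so \eqref{eq:ode} gives \eqref{eq:slow}. It also gives $O_j\to O$, with $|O_j-O|\le C/j$.

In the frame $O_j$, we have $V=2v/\varrho+v^2/\varrho^2$. So \eqref{eq:neutral} gives $V=y\cdot S_jy-2\tr S_j+o(1/j)$ on $\hat M_\tau\cap B_L$. On this set $|x|\le2\varrho$. Passing to $O'$ therefore changes $V-y\cdot S_jy$ by at most $CL/j+CL^2/j^2$. The lemma follows.
\end{proof}

\subsection{From bounded sets to distance $A\sqrt j$}

\begin{proof}[Proof of Proposition \ref{prop:profile}]
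Take $O$, $S_j$ and $N$ from Lemma \ref{lem:inner}. Let $\delta_1$ be given by Lemma \ref{lem:support}, with $\Lambda=\max(15,NA^2)$ and $\eta=\delta$. We choose $A'$ large, then $\gamma\le1/(4A'^2)$ small, then $L$ large, and finally $j$ large. Work in the frame $O'$, put $S=S_j$, and define
\[
\phi=\frac\gamma j(|X|^2-|X|)+\kappa(\tau)\omega,\qquad\kappa(\tau)=j^{-20}e^{j-\tau}+(A'^2j)^{-8}.
\]
We claim that
\begin{equation}\label{eq:barrier}
|V-y\cdot Sy|<\phi\quad\text{on }\hat M_\tau\setminus B_L,\qquad j-20\log j\le\tau\le j .
\end{equation}

At the initial time this holds because $\kappa\ge1$. For $i$ in this time range, \eqref{eq:slow} gives $|S_i-S|=o(1/j)$. So Lemma \ref{lem:inner} yields $|V-y\cdot Sy|\le2C_*L/j$ on $\hat M_\tau\cap\overline B_L$. For $L$ large, this proves \eqref{eq:barrier} on $|X|=L$.

Consider a first contact point, which must have $|X|>L$. We have $(\square-1)(|X|^2-|X|)\ge|X|/2-2n$ and $\dot\kappa\ge-\kappa$. With \eqref{eq:weight}, this gives
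\[
(\square-1)\phi\ge\frac{\gamma|X|}{4j}+5\kappa\omega .
\]
For $L$ large we also have $2\tr S<\gamma|X|/(8j)$. We compare with Lemma \ref{lem:contact}.
\begin{itemize}
\item If $\kappa\omega\ge\frac14$, then $q\le1<5\kappa\omega$.
\item If $\kappa\omega<\frac14$, then $|X|\le A'\sqrt j$ and $\phi\le\frac12$. For $L$ and $j$ large,
\[
q\le\frac{C|X|^2}{j^2}+\frac{C(\kappa\omega)^2}{|X|^2}\le\frac{\gamma|X|}{8j}+\kappa\omega .
\]
\end{itemize}
In both cases $(\square-1)\phi>2\tr S+q$, a contradiction. This proves \eqref{eq:barrier}.

For $\tau\ge j-10\log j$ and $|X|\le2A\sqrt j$ we have
\[
\phi\le4\gamma A^2+2(5A^2/A'^2)^8\le\delta_1,
\]
by the choice of $A'$ and $\gamma$. Inside $B_L$ the quantity $|V-y\cdot Sy|$ tends to zero. We conclude by Lemma \ref{lem:support}, with $R=A\sqrt j$.
\end{proof}

\section{A dichotomy at one scale}\label{sec:dichotomy}

\subsection{}
Fix a frame and an integer $K\ge1$, and let $d=n+2$. For a $C^K$ map $F$ from $(0,1)^d$ to a Banach space, write
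\[
[F]_K=\max_{1\le|\beta|\le K}\ \sup_z\|\de_z^\beta F(z)\| .
\]
A \emph{chart} is a $C^K$ map $\psi=(a,b)\colon(0,1)^d\to\R^{n+1}\times\R$ with $[\psi]_K\le1$. Its values will serve as centres of rescaling. They need not be singular points, nor lie on the flow.

\subsection{The weak estimate}
The point of the next lemma is that the loss $2\sigma^{-3}$ does not depend on $K$ or $\Lambda$.

\begin{lemma}\label{lem:weak}
Given $K$, $\Lambda\ge15$ and $\sigma\in(0,\frac14]$, there are $\delta>0$ and $C$ with the following property. Let
\[
\rho\le\delta^2,\qquad R^2\ge4096\,nK^3\log(1/\rho),\qquad0\le S\le\Lambda R^{-2},
\]
and put $Z=Z(R,(-2,-1))$. Let $\psi=(a,b)$ be a chart such that each $\M^{\psi(z),\rho}$ is graphical on $Z$, with graph function $r_z$. Assume that on $Z$
\[
|r_z-r_S|\le(d+2)\delta,\qquad|\de_z^\beta r_z|\le\delta\quad\text{for }1\le|\beta|\le K .
\]
Then:
\begin{itemize}
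\item[(i)] the oscillation of $b$ is at most $C\rho$;
\item[(ii)] each $\M^{\psi(z),\sigma\rho}$ is graphical on $Z$, and its graph function $\tilde r_z$ defines a $C^K$ map into $C(\overline Z)$ with $[\tilde r]_K\le2\sigma^{-3}\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Constants may depend on $K,\Lambda,\sigma$, but not on $\delta$. Note that $R$ is large when $\delta$ is small. By Lemma \ref{lem:propagate}, all the flows are graphical on
\[
Z'=Z\big(\tfrac9{10}R,(-\tfrac74,-\tfrac{\sigma^2}2)\big),
\]
and $\|r_z-r_S\|_{C^{K+3}(Z')}$ is as small as we wish. In particular the flows $\M^{\psi(z),\sigma\rho}$ are graphical on $Z$.

Varying $z$ translates one and the same smooth flow. By the implicit function theorem, $r_z$ is $C^K$ in $z$, and on $Z'$
\begin{equation}\label{eq:crude}
|\de_z^\beta r_z|\le C\rho^{-2K},\qquad\de_{z_i}r_z=\rho^{-2}(\de_{z_i}b)\,\de_sr_z+O(\rho^{-1}).
\end{equation}
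At $y=0$ and $s=-\frac32$ we have $|\de_sr_z|\ge c$ and $|\de_{z_i}r_z|\le\delta$. So $|\de_{z_i}b|\le C\rho$, which proves (i).

For (ii), fix $z$ and let $w_\beta=\de_z^\beta r_z$. Differentiating \eqref{eq:graph} gives
\[
\de_sw_\beta=\mathbf a:\nabla^2w_\beta+\mathbf b\cdot\nabla w_\beta+\mathbf c\,w_\beta+f_\beta .
\]
This equation is uniformly parabolic, its coefficients are bounded in $C^1$, and $\mathbf a_{y_iy_i}\le1$. The coefficient $\mathbf c$ is close to $m/r_S^2$, which is at most $1/(2|s|)$ because $S\ge0$. Hence $\mathbf c\le1/|s|$, and the equation for $|s|w_\beta$ has a nonpositive coefficient of order zero.

The term $f_\beta$ vanishes when $|\beta|=1$. In general it is a sum of products of a smooth function of $(r_z,\nabla r_z,\nabla^2r_z)$ with at least two factors $\nabla^iw_{\beta'}$, where $i\le2$ and $1\le|\beta'|<|\beta|$.

For real $p\in[0,K]$, set
\[
Z_p=\Big\{|y|\le\frac R2-\frac{pR}{4K},\quad-\frac32+\frac p{4K}\le s\le-\sigma^2\Big\}.
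\]
We prove by induction on $p=|\beta|$ that
\begin{equation}\label{eq:induction}
|s||w_\beta|\le2\delta\quad\text{and}\quad\|w_\beta\|_{C^{2,1/2}}\le C\delta\qquad\text{on }Z_p,
\end{equation}
where the H\"older norms are parabolic and are taken on unit neighbourhoods. The inductive hypothesis gives $\|f_\beta\|_{C^{0,1/2}}\le C\delta^2$ on $Z_{p-1}$.

Fix a point of $Z_{p-1/2}$, with $y$-coordinate $y^0$, and put $\ell=R/(8K\sqrt n)$ and $\lambda=\ell/8$. On the part of $Z_{p-1}$ where $|y-y^0|_\infty\le\ell$, compare $\pm|s|w_\beta$ with
\[
\tfrac32\delta+C\delta^2(s+2)+C\rho^{-2K}\sum_{i,\pm}\exp\Big(\lambda\big(\pm(y_i-y_i^0)-\ell\big)+2\lambda^2(s+2)\Big).
\]
Each exponential is a supersolution, since $2\lambda^2\ge\lambda^2+|\mathbf b|\lambda$ for $R$ large. The first term dominates at the initial time, which belongs to $(-2,-1)$. The second term absorbs the source. The third dominates on the lateral boundary, by \eqref{eq:crude}.

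The maximum principle therefore gives, at $y=y^0$,
\[
|s||w_\beta|\le\tfrac32\delta+C\delta^2+C\rho^{-2K}e^{-\ell^2/16}.
\]
Our lower bound on $R$ yields $e^{-\ell^2/16}\le\rho^{4K}$. As $\rho\le\delta^2$, we get $|s||w_\beta|\le2\delta$ on $Z_{p-1/2}$, provided $\delta$ is small. Interior Schauder estimates complete the proof of \eqref{eq:induction}.

Finally, $\tilde r_z(\vartheta,y,s)=\sigma^{-1}r_z(\vartheta,\sigma y,\sigma^2s)$. When $(\vartheta,y,s)\in\overline Z$, the right-hand side is evaluated in $Z_K$, at a time of modulus at least $\sigma^2$. So (ii) follows from \eqref{eq:induction}.
\end{proof}

\subsection{Improvement or confinement}
The next lemma is Yomdin's renormalization step \cite{Y,G}. We need it for maps into a Banach space, with constants independent of the space.

\begin{lemma}\label{lem:dichotomy}
Let $\psi$ be a chart, $\mathcal X$ a Banach space, and $\Psi\colon(0,1)^d\to\mathcal X$ a $C^K$ map with $[\Psi]_K\le M$, where $M\ge1$. Then $\{\|\Psi\|\le2\}$ is covered by the images of at most $C(d,K)M^{d/K}$ maps $\varphi\colon(0,1)^d\to(0,1)^d$ of class $C^K$ such that
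\[
\psi\circ\varphi\ \text{is a chart}\qquad\text{and}\qquad[\Psi\circ\varphi]_K\le1 .
\]
\end{lemma}

\begin{proof}
All constants depend only on $d$ and $K$. Cover $(0,1)^d$ by $CM^{d/K}$ open subcubes of side $M^{-1/K}$, and rescale one of them to $(0,1)^d$. The derivatives of $\Psi$ of order $K$ are now bounded by $1$. So its Taylor polynomial $\mathsf P$ of degree $K-1$ at the centre satisfies $\|\Psi-\mathsf P\|_{C^K}\le C$.

The coefficients of $\mathsf P$ span a subspace of $\mathcal X$ of dimension at most $C$. By John's theorem this subspace has a Euclidean norm with $|\cdot|\le\|\cdot\|\le C|\cdot|$. On the set to be covered we have $|\mathsf P|\le C_1$. There are two cases.

\emph{Improvement.} If $|\mathsf P|\le C_1$ on the whole cube, then all its coefficients are bounded. Hence $[\Psi]_K\le C$, and we take $\varphi$ to be the identity.

\emph{Confinement.} Otherwise the set to be covered is confined to the sublevel set $\{|\mathsf P|\le C_1\}$. We apply (C) to
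\[
Y=\{(z,\mathsf P(z)/C_1):\ z\in(0,1)^d,\ |\mathsf P(z)|\le C_1\}.
\]
This covers the sublevel set by the images of at most $C$ maps $\varphi$ with $[\varphi]_K\le1$ and $[\mathsf P\circ\varphi]_K\le C$. Writing $\Psi\circ\varphi=\mathsf P\circ\varphi+(\Psi-\mathsf P)\circ\varphi$, the chain rule gives $[\Psi\circ\varphi]_K\le C$.

In both cases we also have $[\psi\circ\varphi]_K\le C$. A last subdivision into at most $C$ cubes reduces both bounds to $1$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Near a cylindrical point with $k=0$, the flow is a smooth convex sphere shrinking to that point. Such points are isolated in the singular set, so there are countably many of them.

Fix $k\ge1$, an integer $N$, and $\eps\in(0,1)$. Let $\mathcal S$ be the set of cylindrical points with this $k$ for which Proposition \ref{prop:profile} holds with this $N$. For each point of $\mathcal S$, fix the corresponding frame and matrices. It suffices to write $\mathcal S$ as a countable union of sets whose time projections have upper Minkowski dimension at most $(3d+2)\eps$.

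\smallskip
\textbf{Step 1. Choice of constants.} Choose $K\ge2d/\eps$. Then choose an integer $h\ge3$ so large that $\sigma=e^{-h/2}$ satisfies
\begin{equation}\label{eq:count}
C(d,K)(2\sigma^{-3})^{d/K}\le e^{\eps h},
\end{equation}
where $C(d,K)$ is the constant in Lemma \ref{lem:dichotomy}. This is possible because $3d/(2K)<\eps$. Put
\[
c_0=4096\,nK^3,\qquad A=2\sqrt{c_0/\eps},\qquad\Lambda=\max(15,\,c_0N/\eps),
\]
and take $\delta$ from Lemma \ref{lem:weak}.

We decompose $\mathcal S$ according to the integer $j_*$ given by Proposition \ref{prop:profile} for $A$, $\delta$ and $l=K+3$. Let $\mathcal S_*$ be one of these countably many pieces.

Let $J$ be a large multiple of $h$, and let $J_0$ be the least multiple of $h$ with $J_0\ge\eps J$. Put $R=\sqrt{c_0J}$ and $Z=Z(R,(-2,-1))$. For $J_0\le j\le J$ we have
\[
j\ge j_*,\qquad\rho_j\le\delta^2,\qquad c_0\log(1/\rho_j)\le R^2,\qquad2R\le A\sqrt j .
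\]
Moreover, the matrices of every point of $\mathcal S_*$ satisfy $|S_j|\le\Lambda R^{-2}$.

\smallskip
\textbf{Step 2. Grouping points with the same shape.} By \eqref{eq:slow}, the sequences $(JS_j)_{J_0\le j\le J}$ are uniformly bounded and uniformly Lipschitz as functions of $j/J$. So we can sort the points of $\mathcal S_*$ into a number of groups, independent of $J$, within which these sequences differ by at most $\delta/(c_0\sqrt n)$. We subdivide the groups so that the frames differ by at most $1/J$. This gives at most $CJ^C$ \emph{classes}.

Fix a class $\mathcal C$. From now on we use the frame and the matrices $S_j$ of one of its points. If $S_j'$ are the matrices of another point of $\mathcal C$, then on $Z$
\[
|r_{S_j}-r_{S'_j}|\le\sqrt n\,R^2|S_j-S_j'|\le\delta .
\]
By Proposition \ref{prop:profile}, for every $P\in\mathcal C$ and $J_0\le j\le J$,
\begin{equation}\label{eq:class}
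\M^{P,\rho_j}\text{ is graphical on }Z,\qquad|r-r_{S_j}|\le2\delta .
\end{equation}

Call a chart $\psi$ \emph{$j$-admissible} if:
\begin{itemize}
\item its image meets $\mathcal C$;
\item each $\M^{\psi(z),\rho_j}$ is graphical on $Z$;
\item the graph functions satisfy $|\de_z^\beta r_z|\le\delta$ on $Z$ for $1\le|\beta|\le K$.
\end{itemize}
By \eqref{eq:class}, such a chart has $|r_z-r_{S_j}|\le(d+2)\delta$ for all $z$. So Lemma \ref{lem:weak} applies to it, with $\rho=\rho_j$ and $S=S_j$.

\smallskip
\textbf{Step 3. The first covering.} The set $\mathcal C$ is bounded. We cover it by at most $Ce^{3dJ_0/2}$ open cubes of side $\rho_{J_0}^3$ that meet it, and parametrize them affinely.

If $P\in\mathcal C$ lies in such a cube, then $\M^{P,\rho_{J_0}}$ is graphical on $Z(2R,(-3,-\frac12))$, with $C^{K+3}$ bounds independent of $J$. Moving the centre within the cube translates this flow by $O(\rho_{J_0})$ in spacetime. By the implicit function theorem, the translates are graphical on $Z$, and $|\de_z^\beta r_z|\le C\rho_{J_0}\le\delta$ for $J$ large. So these charts are $J_0$-admissible.

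\smallskip
\textbf{Step 4. Iteration.} Let $\psi$ be $j$-admissible, with $j+h\le J$. Note that $\rho_{j+h}=\sigma\rho_j$. By Lemma \ref{lem:weak}(ii), the map
\[
\Psi(z)=\delta^{-1}(\tilde r_z-r_{S_{j+h}})\in C(\overline Z)
\]
satisfies $[\Psi]_K\le2\sigma^{-3}$. By \eqref{eq:class} at the index $j+h$, we have $\|\Psi(z)\|\le2$ whenever $\psi(z)\in\mathcal C$.

Apply Lemma \ref{lem:dichotomy}, and discard those charts $\psi\circ\varphi$ whose image misses $\mathcal C$. The remaining ones are $(j+h)$-admissible, and they cover the part of $\mathcal C$ in the image of $\psi$. By \eqref{eq:count} there are at most $e^{\eps h}$ of them.

After $(J-J_0)/h$ steps, $\mathcal C$ is covered by at most $Ce^{3dJ_0/2}e^{\eps J}$ charts that are $J$-admissible. By Lemma \ref{lem:weak}(i), time varies by at most $Ce^{-J/2}$ on each of them.

Summing over the classes, the time projection of $\mathcal S_*$ is covered by
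\[
CJ^Ce^{(3d/2+1)\eps J}\quad\text{intervals of length}\quad Ce^{-J/2},
\]
where $C$ does not depend on $J$. This holds for all large multiples $J$ of $h$. So the upper Minkowski dimension of this projection is at most $(3d+2)\eps$.

Taking the union over $j_*$, $N$ and $k$, the times of cylindrical singularities have packing dimension at most $(3d+2)\eps$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The singular set is compact, and so is its time projection. By Theorem \ref{thm:main} this projection has dimension zero, so it contains no nontrivial interval. Hence each connected subset of the singular set projects to a single time. In the mean convex case, the singular times are the critical values of the arrival time \cite{CM3}.
\end{proof}

\end{document}
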